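\documentclass[letterpaper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\newtheorem*{mainintro}{Theorem \ref{main}}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\mc}[1]{\mathcal{#1}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\Gm{\mathbb{G}_m}
\def\Aff{\mathbb{A}}
\def\O{\mathcal{O}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\T{\mathcal{T}}
\def\A{\mathcal{A}}
\def\bA{\mathbf{A}}
\def\bT{\mathbf{T}}
\def\h{\mathfrak{h}}
\def\la{\lambda}
\def\tX{\widetilde{X}}
\def\reg{\mathrm{reg}}
\def\fin{\mathrm{fin}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
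\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\slope}{sl}

\title{Quantized symplectic singularities: translation bimodules and Morita equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Morita problem for filtered quantizations of conical symplectic singularities, a class of algebras that contains the classical generalized Weyl algebras. We prove that if two such algebras are Morita equivalent, then the underlying Poisson varieties are isomorphic, the periods differ by the class of a line bundle, and the translation bimodule of that line bundle is itself a Morita equivalence. The periods are arbitrary, and no symplectic resolution is assumed to exist. It follows that Morita equivalent quantizations are always strongly graded Morita equivalent. We also classify all of these algebras up to isomorphism, and the simple ones up to Morita equivalence.
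\end{abstract}

\maketitle

\section{Introduction}

Many algebras of representation theory arise from the following construction.

\begin{defn}[Quantized symplectic singularity]
Let $R=\bigoplus_{i\ge0}R_i$ be a finitely generated graded Poisson algebra with $R_0=\C$ and with bracket of degree $-d<0$. We call $X=\spec R$ a \emph{conical symplectic singularity} if $X$ is normal, $X^{\reg}$ is symplectic, and the symplectic form $\omega$ extends to a regular form on a resolution \cite{Bea}. A \emph{quantization} of $X$ is a filtered algebra $A$ with $[A_{\le i},A_{\le j}]\subset A_{\le i+j-d}$, together with an isomorphism $\gr A\cong R$ of graded Poisson algebras.
\end{defn}

The classical generalized Weyl algebras $T(v)$ with $\deg v=m\geq 1$ are the quantizations of the surface $xy=z^m$. Other examples are the central reductions of semisimple enveloping algebras and of finite W-algebras, spherical symplectic reflection algebras, and quantized hypertoric and quiver varieties. All isomorphisms and Morita equivalences of complex algebras will be $\C$-linear.

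Losev \cite{L2} showed that the quantizations of $X$ form a family $A_\la$. The \emph{period} $\la$ lies in a vector space $\h$ and is determined up to a finite Weyl group $W$. The space $\h$ is spanned by a finitely generated group $\Lambda$ of line bundles. Quantizing $\chi\in\Lambda$ gives a Harish-Chandra $(A_{\la+\chi},A_\la)$ bimodule. We call its double dual $M_{\la,\chi}$ the \emph{translation bimodule}.

To compare different varieties, fix for each $X$ a maximal torus $H$ in the group of graded automorphisms of $R$ that rescale the bracket.

\begin{defn}
A Poisson isomorphism $g:X\to X'$ is \emph{toral} if $g^{-1}H'g=H$. Such a map identifies each quantization $B$ of $X'$ with some $A_\mu$ (see \S 2). We call $\mu$ a \emph{period of $(B,g)$}.
\end{defn}

Hodges solved the Morita problem for the primitive quotients of $U(\mathfrak{sl}_2)$ in \cite{H1} and posed it for the algebras $T(v)$ in \cite{H2}; see also \cite{RS}. Shipman \cite{Sh} classified the $T(v)$ up to strongly graded Morita equivalence. He asked whether an arbitrary equivalence can always be replaced by a graded or anti-graded one. The closest results to ours are due to Tikaradze. He treated Kleinian singularities with generic parameters \cite{T1}, and then symplectic reflection algebras of products of Kleinian groups, with an application to the $T(v)$ \cite{T2}. Berest, Etingof and Ginzburg \cite{BEG} treated Cherednik algebras of $S_n$ with transcendental parameter. The isomorphism problem for Kleinian singularities of types $A$ and $D$ was solved in \cite{BJ,Lev}, and \emph{filtered} isomorphisms for general $X$ are studied in \cite{L2}.

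Our main result says that for every $X$ and every period, translation accounts for all coincidences of Morita classes. The word ``type'' refers to a sign condition on integral roots, defined in \S 4.

\begin{mainintro}
Let $A_\la$ be a quantization of $X$ and let $B$ be a quantization of $X'$. Then $A_\la$ and $B$ are Morita equivalent if and only if there are a toral isomorphism $g:X\to X'$ and a class $\chi\in\Lambda$ such that $\la+\chi$ is a period of $(B,g)$ and $M_{\la,\chi}$ is invertible. In that case we can arrange that $\la$ and $\la+\chi$ have the same type. The two algebras are isomorphic if and only if we can take $\chi=0$.
\end{mainintro}

An arbitrary Morita equivalence need not respect any filtration or grading. Nevertheless, the theorem gives a positive answer to Shipman's question for all conical symplectic singularities (Corollary \ref{graded}). It also gives classifications in terms of periods alone for all simple quantizations, and for the finite W-algebras of simply laced type (Corollaries \ref{simple} and \ref{walg}).

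In section 2 we recall the geometry that we need and prove two lemmas. The first deforms any Poisson isomorphism to a toral one. The second concerns rigid bundles on resolved double points, and it is the source of the Weyl group in the theorem.

In section 3 we reduce modulo a prime $p$ at which the periods lie in $\F_p$. We show that the center of $A_\la$ is then the coordinate ring of $X$ itself, and that $A_\la$ comes from a rigid Azumaya algebra. The models for this are \cite{BMR,BK,Ka2}, which concern smooth varieties. We give a direct proof that allows for the singularities of a terminalization.

In section 4 we prove the theorem. The idea of studying a Morita equivalence through the map it induces on centers modulo $p$ is taken from \cite{BKK,T1,T2}. The main difficulty is that modulo $p$ all of our periods differ by line bundles. We therefore attach a line bundle to the equivalence in characteristic zero, and show that this is the one seen modulo $p$.

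\section{Symplectic singularities}

Let $\dim X=2n$, and let $e$ be the cocharacter of $H$ that defines the grading. Fix a $\Q$-factorial terminalization $\rho:\tX\to X$ and put $V=\tX^{\reg}$. We use the following facts; see \cite{Ka1,N}, \cite[\S 2]{L2} and \cite{LMM}.

\begin{itemize}
\item[(G1)] $X$ and $\tX$ have rational Gorenstein singularities, and $\tX\setminus V$ has codimension at least $4$. Hence $H^0(V,\O)=R$ and $H^1(V,\O)=H^2(V,\O)=0$. The group $\Lambda=\Pic V$ is finitely generated, and $c_1$ identifies $\Lambda\otimes\C$ with $\h=H^2(V,\C)$.

\item[(G2)] $X$ has finitely many symplectic leaves. Let $X^\circ$ be the union of those of codimension at most $2$, and put $Y=\rho^{-1}(X^\circ)\subset V$. Transversally to a leaf of codimension $2$, the map $Y\to X^\circ$ is the minimal resolution of a rational double point. So $Y$ is obtained from $X^\circ$ by repeatedly blowing up the singular locus. Each exceptional prime divisor $D_j$ of $\rho$ lies over the closure of such a leaf. The matrix of degrees of the $D_j$ on the exceptional curves of $Y$ has linearly independent rows.
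\end{itemize}

The exceptional curves over a point of the $i$th leaf of codimension $2$ are the simple roots of an $ADE$ root system, with Weyl group $\widehat W_i$. A \emph{root} will mean a root of one of these systems. Taking degrees on these curves sends $\la\in\h$ to a weight $\la_i$, which is invariant under monodromy along the leaf. Namikawa's Weyl group $W$ is the product of the monodromy invariants of the groups $\widehat W_i$. It acts on the span of the $D_j$ and fixes the classes with all $\la_i=0$. Two invariant weights that are conjugate under $\widehat W_i$ are conjugate under its invariant subgroup, as one sees by making both dominant. Therefore $\la$ and $\mu$ are $W$ conjugate if and only if
\begin{equation}\label{criterion}
\la-\mu \text{ is a linear combination of the } D_j, \quad\text{and}\quad \la_i\in\widehat W_i\,\mu_i \text{ for all } i.
\end{equation}

\begin{lemma}\label{weights}
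A nonzero homogeneous $j$-form on $X^{\reg}$ with $j>0$ has positive weight. In particular there are no nonzero vector fields of degree $\le -d$ and no nonzero bivector fields of degree $\le-2d$. The Chern class map $\Lambda\otimes\C\to H^1(V,\Omega^1)$ is injective.
\end{lemma}
\begin{proof}
Reflexive forms have functorial pullbacks along all morphisms of klt varieties \cite{Keb}. Let $\beta$ have weight $w$, and pull it back along the action map $\Aff^1\times X\to X$. The result restricts to $t^w\beta$ on $\{t\}\times X$ for $t\neq0$, and to zero for $t=0$. So $w>0$. The second claim follows by contracting with $\omega$, which has weight $d$. Finally, if an element of $\Lambda\otimes\C$ maps to zero in $H^1(V,\Omega^1)$, then its de Rham class is represented by a global $2$-form of weight zero, and so it vanishes.
\end{proof}

Next we recall the quantizations. We write $\Gamma^{\fin}$ for the span of the homogeneous global sections. The following facts are in \cite{L1}, \cite[\S 3]{L2}, \cite[\S\S 3, 5]{BPW} and \cite{L3}. The sheaves are constructed on $V$ and then pushed forward to $\tX$.

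\begin{itemize}
\item[(Q1)] There is an $H$ equivariant flat formal deformation $\D$ of $\O_{\tX}$ over the completion of $\C[\h][\hbar]$, where $\h^*$ and $\hbar$ have the weight of $\omega$. It is commutative modulo $\hbar$, and $\hbar^{-1}[\, ,\,]$ lifts the Poisson bracket. It has an anti-automorphism that lifts the identity of $\O_{\tX}$, fixes $\h^*$, and sends $\hbar$ to $-\hbar$.

\item[(Q2)] Let $\D_\la$ be the quotient of $\D$ by the relations $a=\hbar\, a(\la)$ for $a\in\h^*$, and let $A_\la=\Gamma^{\fin}(\D_\la)/(\hbar-1)$. Every quantization of $X$ is isomorphic, as a quantization, to $A_\la$ for exactly one $W$ orbit of periods $\la$.

\item[(Q3)] Each $\chi\in\Lambda$ lifts to an equivariant right $\D$ module $\T_\chi$ on $V$. The lift is unique once $\chi$ is linearized. It is an invertible bimodule, and it specializes to a $(\D_{\la+\chi},\D_\la)$ bimodule $\T_{\la,\chi}$ with coherent direct image on $\tX$. If $\chi$ is Cartier on $\tX$, then $\T_\chi$ is invertible on all of $\tX$. The associated graded module of $\Gamma^{\fin}(\T_{\la,\chi})/(\hbar-1)$ is a submodule of $\Gamma(V,\chi)$, and the two agree over $X^{\reg}$.
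\end{itemize}

If we replace $e$ by another cocharacter of $H$ with positive weights, then $\Gamma^{\fin}(\D_\la)$ does not change. So $A_\la$ keeps its algebra structure and its period, and only its filtration changes. A toral isomorphism carries the grading of $X'$ to such a cocharacter. Applying (Q2) to this cocharacter defines the periods of a pair $(B,g)$.

We define $M=M_{\la,\chi}$ to be the double dual of the right $A_\la$ module $\Gamma^{\fin}(\T_{\la,\chi})/(\hbar-1)$. It is a Harish-Chandra bimodule, finitely generated and torsion free of rank one on each side. Since $R$ is normal, $A_{\la+\chi}$ is a maximal order \cite[\S 5.1]{MR}, and so $\End_{A_\la}M=A_{\la+\chi}$. Thus $M$ is invertible if and only if it is a progenerator over $A_\la$. This means that the two evaluation maps
\begin{equation}\label{eval}
M^*\otimes M\to A_\la,\qquad M\otimes M^*\to A_{\la+\chi}
\end{equation}
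are surjective.

\begin{defn}
Two Poisson isomorphisms $X\to X'$ over an algebraically closed field are \emph{isotopic} if they can be joined by a chain of algebraic families of Poisson isomorphisms, each parameterized by a smooth connected curve.
\end{defn}

For instance, suppose that a Poisson isomorphism and its inverse preserve the increasing filtrations by degree, or the decreasing ones. Conjugating by $\Gm$ and passing to the limit shows that it is isotopic to its associated graded map.

\begin{lemma}\label{toral}
Every Poisson isomorphism $\phi:X\to X'$ of conical symplectic singularities is isotopic to a toral one.
\end{lemma}
\begin{proof}
The Hamiltonian vector fields of negative degree integrate to a unipotent algebraic group acting on $X$. Their values at the cone point $0$ span the tangent space of the leaf through $0$, because the other homogeneous fields vanish there. Orbits of unipotent groups on affine varieties are closed, so the group is transitive on this leaf. It is the only closed leaf of $X$, and $\phi$ preserves closed leaves. So we may assume that $\phi(0)=0$, and we use $\phi$ to identify $R'$ with $R$.

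Let $\widehat R$ be the completion at $0$, and let $G$ be the pro-algebraic group of automorphisms of $\widehat R$ that rescale the bracket. By \cite{HM} we can write $G=L\ltimes U$ with $U$ pro-unipotent and $L\supset H$ reductive, and every torus in $G$ is $U$ conjugate into $L$. An element that commutes with $e$ is a graded automorphism of $R$. Hence $H$, and likewise $H'$, is a maximal torus of $G$. So there are $u\in U$ and $l\in[L^0,L^0]$ such that $ul$ conjugates $H$ to $H'$. The finite vectors in $\widehat R$ for either torus are exactly $R$, so $ul$ preserves $R$. It remains to show that $ul$ is isotopic to the identity.

The sum of the Weyl group conjugates of $e$ is a central cocharacter of $L^0$ with positive weights. Its finite vectors are again $R$. Therefore $L^0$ acts algebraically on $X$, and $l$ is isotopic to the identity. In particular $u$ preserves $R$. Write $u=u^-u^+$, where $\log u^-$ has negative weights and $\log u^+$ has nonnegative weights for $e$. A derivation of negative degree is locally nilpotent on $R$, so $u^-$ is an automorphism of $R$ isotopic to the identity. Then $u^+$ is an automorphism of $R$ that preserves the decreasing filtration, so it is isotopic to its associated graded map. That map is a unipotent element of the algebraic group of graded Poisson automorphisms, and hence is isotopic to the identity.
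\end{proof}

Now let $\Sigma$ be the spectrum of a complete local rational double point containing a field, with separably closed residue field. Let $\widetilde\Sigma$ be its minimal resolution, and assume that the reduced exceptional fiber $F$ is an $ADE$ configuration of projective lines. The \emph{slope} $\slope(\E)=c_1(\E)/\operatorname{rk}\E$ of a vector bundle on $\widetilde\Sigma$ is a rational weight. We call $\E$ \emph{rigid} if $H^1(\widetilde\Sigma,\mc{E}nd\,\E)=0$. The next proof moves a rigid bundle to the globally generated extension considered by Artin and Verdier \cite{AV}.

\begin{lemma}\label{surface} \mbox{}
\begin{enumerate}
\item If two rigid bundles are isomorphic outside $F$, then their slopes are conjugate under the affine Weyl group.
\item The slopes of the direct summands of a rigid bundle lie in a single closed alcove.
\end{enumerate}
\end{lemma}
\begin{proof}
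Let $\E$ be rigid and put $N=\Gamma(\widetilde\Sigma\setminus F,\E)$. Twisting by an exceptional divisor translates the slope by an element of the root lattice. So we may assume that $\Gamma(\widetilde\Sigma,\E)=N$. Let $\E_0\subset\E$ be the subsheaf generated by $N$. It depends only on the restriction of $\E$ to $\widetilde\Sigma\setminus F$.

Let $C$ be a component of $F$. Since $H^2$ vanishes on $\widetilde\Sigma$, we have $H^1(C,\mc{E}nd\,\E|_C)=0$. So $\E|_C=\O(a)^x\oplus\O(a+1)^y$ with $x>0$. Suppose that $a<0$, and let $\E'$ be the kernel of $\E\to\O_C(a)^x$. Then $\E'$ is locally free, and it contains $\E_0$ because $\O_C(a)$ has no sections. The complex $\operatorname{RHom}(\E,\O_C(a))$ is a space of dimension $x$ in degree zero. So $\E'$ is the image of $\E$ under the inverse twist by the spherical sheaf $\O_C(a)$ \cite{ST}, and $\E'$ is again rigid. Since $c_1(\E')=c_1(\E)-xC$, the slope is reflected in the wall $\langle\,\cdot\,,C\rangle=a+1$. The slope of each direct summand undergoes the same reflection.

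Each such step reduces the total length of $\E/\E_0$ at the generic points of $F$. So we eventually reach a bundle $\E$ whose restriction to each component is globally generated. We claim that now $\E=\E_0$. Since $F$ is a tree, $\E|_F$ is globally generated, and it is enough to prove that $H^1(\E(-F))=0$. For an exceptional divisor $Z>0$ we have
\[
2Z\cdot(Z+F)=Z^2+(Z+F)^2-F^2\le-2.
\]
So some component $C$ of $Z$ satisfies $(Z+F)\cdot C\le-1$. The kernel of $\E(-F)|_Z\to\E(-F)|_{Z-C}$ is the twist of $\E|_C$ by a line bundle of degree at least $-1$, and it has no $H^1$. By induction $H^1(Z,\E(-F)|_Z)=0$ for all $Z$, and the theorem on formal functions proves the claim. This gives (i).

For (ii), it suffices to show that every summand $\mc G$ of $\E_0$ has slope in the fundamental alcove. Its slope is dominant because $\mc G$ is globally generated. Let $r$ be its rank, and let $Z$ be the fundamental cycle, which is the highest root. The module $\Gamma(\mc G)$ is maximal Cohen--Macaulay over a ring of multiplicity $2$, so it has at most $2r$ generators. It surjects onto $H^0(Z,\mc G|_Z)$, because $\mc G(-Z)$ is globally generated and so has no $H^1$. That space has dimension $r+c_1(\mc G)\cdot Z$ over the residue field. Hence $\langle\slope(\mc G),Z\rangle\le1$.
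\end{proof}

\section[Reduction modulo p]{Reduction modulo $p$}

Suppose that finitely many objects are defined over a finitely generated ring $S\subset\C$. By Cassels' theorem \cite{Cas}, $S$ embeds in $\Z_p$ for infinitely many primes $p$. A \emph{reduction} is a choice of such an embedding, followed by base change to $\F_p$. We are free to enlarge $S$ first. So we may assume that $p$ is large, and that the reduction has any given property that holds over a dense open subset of $\spec S$. The coordinates of our periods will lie in $S$, so the periods reduce to elements of $\Lambda/p\Lambda$.

The sheaf $\D$ involves power series, and we must explain why it has a model over $S$. Choose ample Cartier classes that form a basis of a subgroup $\Lambda_c\subset\Lambda$ of finite index, and let $\Lambda_c^+$ be the monoid they generate. By Lemma \ref{weights} and the positivity of the grading, $\D$ and the $\T_\chi$ have no nontrivial automorphisms as graded deformations. So there are canonical isomorphisms $\T_\chi\otimes\T_{\chi'}\cong\T_{\chi+\chi'}$, and
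\[
\mc R=\bigoplus_{\chi\in\Lambda_c^+}\Gamma^{\fin}(\T_\chi)
\]
is an algebra to which the anti-automorphism of (Q1) extends. By Kawamata--Viehweg vanishing, $\mc R/(\h^*,\hbar)$ is the multihomogeneous coordinate ring of $\tX$. Thus $\mc R$ is a graded flat deformation of the finitely generated commutative algebra $\mc R/\hbar$, and it has a flat model over some $S$. Completed localization of this model gives models of $\D$ and of the $\T_\chi$ for $\chi\in\Lambda_c$. A coherent graded $\D_\la$ module is presented by a matrix over $\mc R$, so it too has a model. By generic flatness, any finite list of kernels, cokernels, duals and associated graded modules commutes with reduction, and a nonzero finitely generated module remains nonzero.

The geometric statements in (G1) and (G2), and the weight bounds of Lemma \ref{weights}, remain true after reduction. We may also assume that
\begin{equation}\label{hodge}
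\text{all weights of } H^1(V,\Omega^1) \text{ exceed } -p,\quad\text{and}\quad \Lambda/p\Lambda\to H^1(V,\Omega^1) \text{ is injective.}
\end{equation}
Indeed, dualizing a resolution of the tangent sheaf gives a complex of vector bundles on $\tX$ that resolves $\Omega^1$ on $V$. By (G1), its hypercohomology on $\tX$ computes $H^1(V,\Omega^1)$. So this group is a finitely generated $R$ module that commutes with reduction.

For the rest of this section, all symbols denote reductions. We extend scalars to $k=\overline{\F}_p$ when we discuss points or isotopies. The center of $\D_\la$ or $A_\la$ has the usual Poisson bracket $\{z,z'\}_p=[\tilde z,\tilde z']/p$, computed with lifts to $\Z_p$.

\begin{prop}\label{center}
There is a unique ring homomorphism $s:\O_{\tX}\to\D_\la$ that has central image, multiplies degrees by $p$, and satisfies $s(f)\equiv f^p \bmod \hbar$. It identifies $R$ with the center of $A_\la$, and in $A_\la$ we have $\{s(f),s(g)\}_p=-s(\{f,g\})$.
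\end{prop}
\begin{proof}
It is enough to work on $V$. We use a cover by $\Gm$ stable affine open sets.

We begin with a formula. Write $\xi_f=\{f,\cdot\}$. Since $\omega$ is exact, the $p$th power of a Hamiltonian field is Hamiltonian, say $\xi_f^p=\xi_u$. Call $z_f\in\D_\la$ an \emph{admissible lift} of $f^p$ if $z_f\equiv\tilde f^p-\hbar^{p-1}\tilde u \bmod\hbar^p$ for some lifts $\tilde f,\tilde u$. Then $\ad z_f\equiv0\bmod\hbar^{p+1}$. Let $D$ be an $\hbar$-linear derivation of $\D_\la$. It preserves the bracket modulo $\hbar$, so there is a closed $1$-form $\alpha_D$ with $Dg\equiv\alpha_D(\xi_g)$. Let $\mathsf C$ be the Cartier operator. We combine the identity $D(\tilde g^p)=(\ad\tilde g)^{p-1}D\tilde g$ with Cartier's formula $(\mathsf C\alpha)(\xi)^p=\alpha(\xi^p)-\xi^{p-1}\alpha(\xi)$. For every admissible lift $z_g$, this gives
\begin{equation}\label{cartier}
D(z_g)\equiv-\hbar^{p-1}\,(\mathsf C\alpha_D)(\xi_g)^p \mod \hbar^p.
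\end{equation}

Next we show that there are central admissible lifts. Suppose that $N\ge p+1$, and that every $f^p$ has an admissible lift with $\ad z_f\equiv0\bmod\hbar^N$. Put $D=\hbar^{-N}\ad z_f$ and $b(f,g)=(\mathsf C\alpha_D)(\xi_g)$. This expression is a derivation in $g$, and it does not involve $z_g$. By \eqref{cartier},
\[
[z_f,z_g]\equiv-\hbar^{N+p-1}b(f,g)^p \mod \hbar^{N+p},
\]
so $b$ is skew-symmetric. It follows that $b$ is independent of the lifts and is a global bivector field. Its degree is $-(N+p-1)d/p\le-2d$, so $b=0$ by Lemma \ref{weights}. Hence $\alpha_D$ is exact, and we can change $z_f$ by a multiple of $\hbar^{N-1}$ so that $\ad z_f\equiv0\bmod\hbar^{N+1}$. Passing to the limit, we see that the center $\mc Z$ of $\D_\la$ is a flat deformation of $\O^p$. We regard it as a graded deformation of $\O_V$ in which $\hbar$ has degree $d/p$.

For a suitable lift $\tilde z_f$ to $\Z_p$, the derivation $(p\hbar)^{-1}\ad\tilde z_f$ reduces to $f^{p-1}\xi_f$. Since $\mathsf C(f^{p-1}df)=df$, formula \eqref{cartier} shows that $-\hbar^{-p}\{\,,\}_p$ is a Poisson bracket on $\mc Z$ that deforms the bracket of $V$.

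It remains to trivialize $\mc Z$. Suppose that it has been trivialized modulo $\hbar^N$. The obstruction $\kappa$ to going one step further lies in $H^1(V,T_V)$, and the choices form a torsor under $H^0(V,T_V)$, in both cases in degree $-Nd/p$. Both groups vanish unless $N=jp$. The second vanishes then as well, by Lemma \ref{weights}, and this proves uniqueness. Contracting with $\omega$, we represent $\kappa$ by a cocycle of $1$-forms $\alpha_{ab}$ of weight $w=(1-j)d$.

Suppose that $j\ge2$. By \eqref{hodge} we may assume that $-p<w<0$. The symplectic form extends to $\mc Z$, so $d\alpha_{ab}=\beta_a-\beta_b$ for some local $2$-forms $\beta_a$. If $\iota$ denotes contraction with the Euler field, then
\[
w\,\alpha_{ab}=d(\iota\alpha_{ab})+\iota\beta_a-\iota\beta_b.
\]
This is a coboundary because $H^1(V,\O)=0$. So $\kappa=0$.

Suppose that $j=1$. The period $\la$ is the reduction of some $\chi\in\Lambda_c$, and $\T_\chi$ identifies the centers of $\D_0$ and $\D_\la$. So we may take $\la=0$. The anti-automorphism of (Q1) then acts on $\mc Z$ and changes the sign of $\hbar^p$. Hence $\kappa=-\kappa$, and again $\kappa=0$.

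This constructs $s$. The higher terms of the bracket on $\mc Z$ are bivector fields of degree $\le-2d$, so they vanish. Finally, the symbol of a central element of $A_\la$ is Poisson central, and hence is a $p$th power in the normal ring $R$. So $s(R)$ is the whole center.
\end{proof}

By uniqueness, $s$ is compatible with the torus $H$, with the bimodules $\T_\chi$ for $\chi\in\Lambda_c$, and with the anti-automorphism.

Through $s$, a coherent graded $\D_\la$ module becomes an equivariant coherent sheaf on the completion of $\tX\times\Aff^1$ along $\hbar=0$. Since $\tX$ is projective over a cone, it is the completion of a unique equivariant coherent sheaf on $\tX\times\Aff^1$, which we call its \emph{algebraization}. Every nonempty closed $\Gm$ stable subset of $\tX\times\Aff^1$ meets $\hbar=0$. Let $\bA_\la$ be the algebraization of $\D_\la$, and let $\A_\la$ be its fiber at $\hbar=1$. Its fiber at $\hbar=0$ is the Frobenius pushforward of $\O_{\tX}$. Therefore $\A_\la$ and $A_\la$ are maximal Cohen--Macaulay of rank $p^{2n}$, and $R\Gamma(\tX,\A_\la)=A_\la$.

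\begin{lemma}\label{azumaya}
$\bA_\la$ is an Azumaya algebra on $V\times\Gm$.
\end{lemma}
\begin{proof}
The sheaf $\bA_\la$ is locally free on $V\times\Aff^1$. So the locus there on which $\bA_\la\otimes\bA_\la^{op}\to\mc{E}nd\,\bA_\la$ fails to be surjective is the zero set of a determinant. Functions and Hamiltonian vector fields generate $\mc{E}nd_{\O^p}(\O)$. By Nakayama's lemma, left multiplications and the operators $\hbar^{-1}\ad a$ generate $\mc{E}nd\,\bA_\la$ near $V\times\{0\}$. So the cokernel is killed by a power of $\hbar$ near $V\times\{0\}$. Any other component of the zero set would be a $\Gm$ stable divisor. Its closure would meet $\tX\times\{0\}$ in a divisor, and hence would meet $V\times\{0\}$. This is impossible.
\end{proof}

Let $\chi\in\Lambda$, and write $\chi=\chi'+p\nu$ with $\chi'\in\Lambda_c$. On $V\times\Aff^1$, let $\bT_\chi$ be the algebraization of $\T_{\la,\chi'}$ tensored with the line bundle $\nu$. It is an invertible $(\bA_{\la+\chi},\bA_\la)$ bimodule. Its completion is a right $\D_\la$ module that lifts $\chi$, so by uniqueness of lifts it is $\T_{\la,\chi}$, up to a shift of the grading. Let $\mc M_\chi$ be its fiber at $\hbar=1$. We claim that, as right modules,
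\begin{equation}\label{hull}
M_{\la,\chi}\cong\Gamma(X^{\reg},\mc M_\chi).
\end{equation}
Indeed, the finitely generated graded $R[\hbar]$ module $\Gamma^{\fin}(V,\T_{\la,\chi})$ contains both $\Gamma(V\times\Aff^1,\bT_\chi)$ and the reduction of the corresponding complex module. By (Q3), all three agree along $X^{\reg}\times\{0\}$. Being graded, they agree outside a subset of codimension $2$. Since $A_\la$ is reflexive and is Azumaya in codimension one, the double dual over $A_\la$ is the reflexive hull over $R$. This proves \eqref{hull}.

We will also need a Chern class. Let $\mc N$ be an equivariant coherent $\bA_\la$ module on $V\times\Aff^1$ that is flat over $\Aff^1$. Suppose that its fiber at $\hbar=0$ is the Frobenius pushforward of a sheaf of rank one with determinant $\chi\in\Lambda$. First Chern classes are constant along $\Aff^1$, and Frobenius has degree $p^{2n-1}$ on a divisor. So the fiber $\mc N_1$ at $\hbar=1$ satisfies
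\begin{equation}\label{chern}
c_1(\mc N_1)-c_1(\A_\la)=p^{2n-1}\chi.
\end{equation}

\begin{lemma}\label{degree}
Let $C$ be an exceptional projective line in $Y$, defined over some field extension, and suppose that $\A_\la|_C=\mc{E}nd\,\E$. Then $\deg\E\equiv p^{n-1}\langle\la,C\rangle \bmod p^n$.
\end{lemma}
\begin{proof}
The degree modulo $p^n$ is an invariant of the Azumaya algebra on $C$. It is constant in connected families, and it changes sign when we pass to the opposite algebra. The fibers of $\bA_0$ at $\hbar=1$ and $\hbar=-1$ are opposite, and $p$ is odd, so the lemma holds for $\la=0$. In general, choose $\chi\in\Lambda_c$ that reduces to $\la$, and apply \eqref{chern} to the $(\A_\la,\A_0)$ bimodule $\mc M_\chi$.
\end{proof}

From now on, a hat on a variety, algebra or module denotes base change to the completion $\widehat R$ at the cone point.

\begin{lemma}\label{rigid} \mbox{}
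\begin{enumerate}
\item If a Poisson automorphism $\phi$ of $X$ is isotopic to the identity, then $\widehat{\phi^*A_\la}\cong\widehat{A_\la}$ as $\widehat R$ algebras.
\item If $\widehat M_{\la,\chi}$ is a progenerator over $\widehat{A_\la}$, then $M_{\la,\chi}$ is a progenerator over $A_\la$.
\end{enumerate}
\end{lemma}
\begin{proof}
The modules $A_\la$ and $R$ are Cohen--Macaulay, and $X\setminus X^\circ$ has codimension at least $4$. Hence $H^1(Y,\A_\la)=H^2(Y,\O)=0$, and so $H^1(Y,\A_\la/\O)=0$. This means that every formal deformation of the Azumaya algebra $\A_\la|_Y$ is trivial.

(i) Let $\phi_c$ be a family of Poisson automorphisms over a smooth connected curve. It preserves $X^\circ$, and by (G2) it lifts to a family of automorphisms of $Y$. So the family $\phi_c^*\A_\la|_Y$ is formally constant at each point $c_0$ of the curve. Taking global sections, we see that the family of finite $R$ algebras $\phi_c^*A_\la$ is formally constant at $c_0$. By Artin approximation \cite{Art}, it is constant on an \'etale neighborhood of $(0,c_0)$. So the isomorphism class of its completion at $0$ is a locally constant function of $c$.

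(ii) The algebra $\bA_\la$ is formally constant along $Y\times\{1\}$. So is its module $\bT_\chi$, because $H^1(Y,\A_{\la+\chi})=0$. Let $\mathbf M=\Gamma(X^{\reg}\times\Gm,\bT_\chi)$. Since $\mathbf M$ is equivariant, its fiber at $\hbar=1$ is reflexive, and so it equals $M_{\la,\chi}$ by \eqref{hull}. Thus the pair consisting of $\Gamma(\bA_\la)$ and $\mathbf M$ is formally constant at $\hbar=1$.

Let $\mathbf K\subset X\times\Gm$ be the closed set on which $\mathbf M$ is not a progenerator, and let $K$ be its fiber at $1$. Formal constancy shows that $K\times\Gm\subset\mathbf K$. As $\mathbf K$ is $\Gm$ stable, so is $K$. By hypothesis $0\notin K$, so $K$ is empty.
\end{proof}

\begin{lemma}\label{picard}
The group $\Pic\widehat X^{\reg}$ has no $p$-torsion. If $\chi\in\Lambda$ becomes divisible by $p$ in this group, then the image of $\chi$ in $\Lambda/p\Lambda$ is a linear combination of the $D_j$.
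\end{lemma}
\begin{proof}
A $p$-torsion element of $\Pic\widehat V$ is represented by a closed $1$-form $\alpha$ with $\mathsf C\alpha=\alpha$, and it is trivial if $\alpha$ is the logarithmic derivative of a unit. By Lemma \ref{weights}, $\alpha$ is a series of terms of positive weight. The operator $\mathsf C$ divides weights by $p$, so it kills the lowest term. Since $H^1(V,\O)=0$, that term is $df$ for a homogeneous $f\in R$. We subtract $d\log(1+f)$ and repeat. In the limit we obtain the required unit. So $\Pic\widehat V$ has no $p$-torsion.

The divisors $D_j$ are $\Gm$ stable, so they remain prime in $\widehat V$. Hence $\Pic\widehat X^{\reg}$ is the quotient of $\Pic\widehat V$ by their span. Suppose that $p\theta=\sum m_jD_j$ in $\Pic\widehat V$. Taking degrees on exceptional curves, and using that $p$ is large, we see that $p$ divides each $m_j$. So $\theta=\sum(m_j/p)D_j$. This proves the first claim.

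For the second claim, some class $\chi-\sum m_jD_j$ is divisible by $p$ in $\Pic\widehat V$. So it maps to zero in $H^1(\widehat V,\Omega^1)$, which is the completion of the graded module $H^1(V,\Omega^1)$. Now apply \eqref{hodge}.
\end{proof}

\section{Morita equivalence}

We return to $\C$. The following notion extends the root type of \cite{Sh}.

\begin{defn}[Type]
Two periods $\la$ and $\mu$ have the \emph{same type} if $\mu-\la$ is in the image of $\Lambda$ and, for every root $\alpha$ with $\langle\la,\alpha\rangle\in\Z$, the integers $\langle\la,\alpha\rangle$ and $\langle\mu,\alpha\rangle$ are both positive, both negative, or both zero.
\end{defn}

Let $B$ be a quantization of $X'$ and let $P$ be an invertible $(B,A_\la)$ bimodule. We attach two objects to $P$.

The first is a line bundle. Since both algebras are noetherian domains, $P$ has rank one on each side, and we identify it with a right ideal of $A_\la$. Its Rees module generates a right ideal of $\D_\la$. Let $\mc I$ be the saturation of this ideal with respect to $\hbar$. Then $\mc I/\hbar\mc I$ is a nonzero ideal sheaf on $\tX$. We define $\chi(P)\in\Lambda$ to be its determinant on $V$.

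The second depends on a reduction. By Proposition \ref{center}, the isomorphism of centers induced by $P$ is an isomorphism $\phi_P:X\to X'$ over $\F_p$. It is Poisson. To see this, compute $\{\,,\}_p$ in the center of the Morita context algebra $\left(\begin{smallmatrix}B&P\\P^*&A_\la\end{smallmatrix}\right)$, using diagonal lifts.

\begin{prop}\label{compare}
Let $P$ be an invertible $(A_\mu,A_\la)$ bimodule and put $\chi=\chi(P)$. Fix a reduction of these data as in \S 3, and suppose that $\phi_P$ is isotopic to the identity of $X$.
\begin{enumerate}
\item The periods $\la+\chi$ and $\mu$ satisfy \eqref{criterion} modulo $p$.
\item The periods $\la$ and $\la+\chi$ have the same type.
\item If $\mu=\la+\chi$, then $M_{\la,\chi}$ is invertible.
\end{enumerate}
\end{prop}
\begin{proof}
We work modulo $p$. Put $\mc P=P\otimes_{A_\la}\A_\la$. This is a direct summand of a free $\A_\la$ module. In particular it is torsion free, so it equals the right ideal $P\A_\la$. That ideal is the fiber at $\hbar=1$ of the algebraization of $\mc I$. By \eqref{chern},
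\begin{equation}\label{cP}
c_1(\mc P)-c_1(\A_\la)=p^{2n-1}\chi.
\end{equation}

We can view $P$ as an $R$-linear Morita equivalence between $\phi_P^*A_\mu$ and $A_\la$. By Lemma \ref{rigid}(i), the right module $\widehat P$ therefore underlies an $\widehat R$-linear Morita equivalence between $\widehat{A_\mu}$ and $\widehat{A_\la}$. Choose $\psi\in\Lambda$ with $\la+\psi\equiv\mu \bmod p$. On $\widehat X^{\reg}$, both $\mc P$ and $\mc M_\psi$ are equivalences between the same two Azumaya algebras. Hence
\begin{equation}\label{twist}
\mc P\cong\mc M_\psi\otimes L \quad\text{on } \widehat X^{\reg}
\end{equation}
for some line bundle $L$, which we extend to $\widehat V$. Comparing first Chern classes gives $p^{2n-1}(\chi-\psi-pL)=0$. By Lemma \ref{picard},
\begin{equation}\label{classes}
\chi-\psi=pL \quad\text{in } \Pic\widehat X^{\reg}.
\end{equation}

(i) By \eqref{classes} and Lemma \ref{picard}, the difference $\la+\chi-\mu$ is a linear combination of the $D_j$ modulo $p$. This is the first half of \eqref{criterion}.

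For the second half, let $\Sigma$ be the completed strict henselization of $\widehat X$ at the generic point of the $i$th leaf of codimension $2$. Its minimal resolution $\widetilde\Sigma$ is the pullback of $Y$. The Brauer group of $\widetilde\Sigma$ is that of the exceptional fiber \cite[\S 3]{Gro}, so it vanishes. Hence on $\widetilde\Sigma$ we can write
\[
\A_\la=\mc{E}nd\,\E,\qquad \mc P=\mc{H}om(\E,\E_1),\qquad \mc M_\psi\otimes L=\mc{H}om(\E,\E_2)
\]
for bundles of rank $p^n$. Here $\mc{E}nd\,\E_2=\A_\mu$. The bundles $\E$ and $\E_2$ are rigid, because $\A_\la$ and $\A_\mu$ have no higher cohomology on $\tX$. Since $P$ is a progenerator, $\E$ and $\E_1$ have the same indecomposable summands up to multiplicity. So $\E_1$ is rigid as well.

By Lemma \ref{degree} and \eqref{cP}, there are integral weights $\tilde\la\equiv\la_i$ and $\tilde\mu\equiv\mu_i$ modulo $p$ such that
\[
\slope(\E)=\tilde\la/p,\qquad \slope(\E_1)=(\tilde\la+\chi_i)/p,\qquad \slope(\E_2)=\tilde\mu/p.
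\]
By \eqref{twist}, the bundles $\E_1$ and $\E_2$ are isomorphic outside the exceptional fiber. Lemma \ref{surface}(i) now gives $\la_i+\chi_i\in\widehat W_i\,\mu_i$ modulo $p$.

(ii) The slopes of $\E$ and $\E_1$ are convex combinations, with positive coefficients, of the slopes of the same indecomposable bundles. By Lemma \ref{surface}(ii), they lie in the same facet of the affine root arrangement. Let $\alpha$ be a root of the $i$th system with $m=\langle\la,\alpha\rangle\in\Z$. Then $\langle\tilde\la,\alpha\rangle=m+pj$ for some integer $j$. Our two slopes have the same position relative to the wall $\langle\,\cdot\,,\alpha\rangle=j$. So $m$ and $m+\langle\chi,\alpha\rangle$ have the same sign.

(iii) We may take $\psi=\chi$. Then $L$ is trivial on $\widehat X^{\reg}$, by \eqref{classes} and Lemma \ref{picard}. Now \eqref{hull} and \eqref{twist} give $\widehat M_{\la,\chi}\cong\widehat P$, which is a progenerator. By Lemma \ref{rigid}(ii), the reduction of $M_{\la,\chi}$ is a progenerator. So the cokernels of the maps \eqref{eval} reduce to zero, and therefore they vanish over $\C$.
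\end{proof}

\begin{thm}\label{main}
Let $A_\la$ be a quantization of $X$ and let $B$ be a quantization of $X'$. Then $A_\la$ and $B$ are Morita equivalent if and only if there are a toral isomorphism $g:X\to X'$ and a class $\chi\in\Lambda$ such that $\la+\chi$ is a period of $(B,g)$ and $M_{\la,\chi}$ is invertible. In that case we can arrange that $\la$ and $\la+\chi$ have the same type. The two algebras are isomorphic if and only if we can take $\chi=0$.
\end{thm}

\begin{proof}
(Only if.) Let $P$ be an invertible $(B,A_\la)$ bimodule and put $\chi=\chi(P)$. If $P$ comes from an isomorphism, we identify it with the unit ideal, so that $\chi=0$.

We first bound the degree of $\phi_P$ independently of the reduction. Give $P\subset A_\la$ the induced filtration, which is a good filtration. Each generator of $B$ acts on $P$ by an endomorphism of right modules. So there is a constant $c$ such that $B_{\le m}$ raises the filtration degree by at most $cm$, and this remains true after reduction. Take $0\ne q\in P$ and a homogeneous $f\in R'$. The equation $s(f)\,q=q\,s(\phi_P^*f)$ shows that $\deg\phi_P^*f\le c\deg f$. Exchanging the two sides gives a similar bound for the inverse.

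The Poisson isomorphisms $X\to X'$ that satisfy these bounds are the points of a scheme $I$ of finite type over $S$. Choose a point in each irreducible component of $I_\C$. By Lemma \ref{toral}, these points are isotopic to toral isomorphisms $g_1,\dots,g_r$. After enlarging $S$, every geometric point of $I$ is isotopic to the specialization of some $g_j$.

Let $\Pi_j$ be the $W$ orbit of periods of $(B,g_j)$. For each $\mu\in\Pi_j$, fix an isomorphism $\theta_{j,\mu}:B\to A_\mu$ that is filtered for the grading of $X'$ and has associated graded map $g_j^*$. Condition \eqref{criterion} defines a finite union of linear subspaces. So we can enlarge $S$ once more, in such a way that for each of these finitely many $\mu$, the pair $(\la+\chi,\mu)$ satisfies \eqref{criterion} after reduction only if it does so over $\C$.

Now choose a reduction. The map $\phi_P$ is a point of $I$, so it is isotopic to some $g_j$. Let $\mu\in\Pi_j$. Since $s$ is $H$ equivariant, the map on centers induced by $\theta_{j,\mu}$ is filtered, with associated graded map $g_j^*$. So it too is isotopic to $g_j$. If we use $\theta_{j,\mu}$ to regard $P$ as an $(A_\mu,A_\la)$ bimodule, then the hypothesis of Proposition \ref{compare} holds. This is true for every $\mu\in\Pi_j$. Part (i) of the proposition shows that $\la+\chi\in\Pi_j$. We may therefore take $\mu=\la+\chi$, and parts (ii) and (iii) finish the argument.

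(If.) By the definition of a period, $B\cong A_{\la+\chi}$. The bimodule $M_{\la,\chi}$ gives a Morita equivalence between this algebra and $A_\la$.
\end{proof}

\begin{cor}\label{simple}
Suppose that $A_\la$ and $B$ are simple. Then they are Morita equivalent if and only if, for some toral isomorphism $g$, the pair $(B,g)$ has a period in $\la+\Lambda$.
\end{cor}
\begin{proof}
The images of the maps \eqref{eval} are nonzero two-sided ideals. So every translation bimodule between simple algebras is invertible.
\end{proof}

Let $H_0$ be the identity component of the subgroup of $H$ that preserves the bracket. It acts on every quantization of $X$, which is therefore graded by the characters of $H_0$. For $T(v)$ this is the usual $\Z$ grading. Following \cite{Sh}, we call an equivalence between categories of graded modules \emph{strongly graded} if it commutes with shifts. Given a cocharacter of $H_0$, let $\O^+$ be the category of finitely generated graded modules whose degrees for this cocharacter are bounded below.

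\begin{cor}\label{graded}
If two quantized conical symplectic singularities are Morita equivalent, then for a suitable identification $H_0\cong H_0'$ they are strongly graded Morita equivalent. This equivalence preserves $\O^+$ for every cocharacter.
\end{cor}
\begin{proof}
The toral isomorphism $g$ identifies the two tori. The filtered automorphisms of $B$ that act trivially on $\gr B$ form a unipotent group, so any two lifts of the torus action to $B$ are conjugate. Hence we may assume that $B\cong A_{\la+\chi}$ as graded algebras. The bimodule $M_{\la,\chi}$ is graded by (Q3). It is a direct summand of a finite sum of shifts of $A_\la$, so tensoring with it preserves boundedness below. The same holds for its inverse.
\end{proof}

When $H_0$ has rank one, the identification either preserves or reverses the grading. This is the alternative in Shipman's question.

\begin{cor}\label{walg}
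Let $\mathfrak g$ be a simple Lie algebra of type $ADE$, and let $A_\la$ be a central reduction of the finite W-algebra of a non-regular nilpotent element. Then a quantization $B$ is Morita equivalent to $A_\la$ if and only if, for some toral isomorphism $g$, the pair $(B,g)$ has a period of the same type as $\la$.
\end{cor}
\begin{proof}
Necessity is part of Theorem \ref{main}. Here $X$ is the nilpotent part of a Slodowy slice. The space $\h$ and the roots are those of $\mathfrak g$, and the period is the central character \cite{LNS,L1,BPW}. If $\la$ and $\mu$ have the same type, then they differ by an integral weight. Moreover, a single element of $W$ makes both of them dominant, with the same stabilizer. The translation principle \cite{BG} then gives an invertible Harish-Chandra bimodule between the corresponding quotients of $U(\mathfrak g)$. Losev's restriction functor \cite{L4} is monoidal, so it carries this bimodule to an invertible $(A_\mu,A_\la)$ bimodule.
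\end{proof}

For general $X$, having the same type is not sufficient, because leaves of higher codimension impose further conditions. For example, the spherical Cherednik algebras of $S_3$ at $c=-1/3$ and $c=2/3$ have periods of the same type, but only one of them has finite global dimension. We do not give a numerical test for the invertibility of $M_{\la,\chi}$ in general.

Our proof uses that $P$ is a module, and not a complex, when it applies Lemma \ref{surface}. A version of that lemma for complexes would be the main step toward answering the following question.

\begin{question}
If $A_\la$ and $B$ are derived equivalent, is there a toral isomorphism $g$ such that $(B,g)$ has a period in $\la+\Lambda$?
\end{question}

\end{document}
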